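\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\les}{\lesssim}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Diffusion in a nonlinear Schr\"odinger lattice]{Diffusion of mass in a nonlinear Schr\"odinger lattice with dephasing noise}
\author{Claude}
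\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete cubic Schr\"odinger equation at positive density, with or without a random potential. It is perturbed by a noise that rotates the phase at each site and transports no mass. In every dimension, and for all values of the parameters, we show that (i) the Green-Kubo formula converges to a finite and positive diffusivity; (ii) the equilibrium fluctuations of the mass converge to the conservative stochastic heat equation with this diffusivity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Let $d\geq1$ and $\T_N^d=(\Z/N\Z)^d$. The subject of this paper is the equation
\begin{equation}\label{e.nls}
\dd\psi_x=\ii\Big(\sum_{y\sim x}\psi_y+v_x\psi_x+\lambda|\psi_x|^2\psi_x\Big)\dd t+\ii\sqrt{2\gamma}\,\psi_x\circ\dd B_x,\qquad x\in\T_N^d.
\end{equation}
Here $\lambda\in\R$, $\gamma>0$, the $B_x$ are independent real Brownian motions, and the product is in the Stratonovich sense. The potential is the restriction to $\{0,\ldots,N-1\}^d$ of a family $(v_x)_{x\in\Z^d}$ of bounded i.i.d.\ real random variables with variance $\sigma_v^2$. The case $v\equiv0$ is allowed.

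The mass $n_x=|\psi_x|^2$ satisfies the continuity equation
\begin{equation}\label{e.cont}
\frac{\dd}{\dd t}n_x=-\sum_{y\sim x}j_{x,y},\qquad j_{x,y}=2\,\mathrm{Im}(\bar\psi_x\psi_y),
\end{equation}
in which the noise does not appear. The total mass is conserved, so solutions are global. For $\rho>0$, let $\mu_\rho$ be the law of i.i.d.\ centered, rotation invariant complex Gaussian variables $\psi_x$ for which $n_x$ has mean $\rho$. The stochastic flow of \eqref{e.nls} preserves volume and total mass, hence it preserves $\mu_\rho$. We always start from $\mu_\rho$, and $\E$ denotes the expectation for the resulting stationary process, with $v$ fixed.

Our first theorem concerns the Green-Kubo formula.

\begin{theorem}\label{t.thm1}
There is a deterministic constant $D$, depending on $d$, $\gamma$, $\lambda\rho$ and the law of $v_0$, such that for almost every $v$,
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\bigg|\frac{1}{2\rho^2TN^d}\,\E\bigg[\Big(\int_0^T\sum_{x\in\T_N^d}j_{x,x+e_1}(t)\,\dd t\Big)^2\bigg]-D\bigg|=0.
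\]
It satisfies
\begin{equation}\label{e.bounds}
\frac{\gamma}{\gamma^2+\lambda^2\rho^2+\sigma_v^2/2}\leq D\leq\min\Big\{\frac1\gamma,\ \frac{C(d,\gamma)}{\sqrt{|\lambda|\rho}}\Big\}.
\end{equation}
\end{theorem}

In particular $D>0$, and $D$ is a nonconstant function of the density when $\lambda\neq0$. The second theorem says that $D$ governs the evolution on the diffusive scale. For $F\in C^\infty(\T^d)$, set
\[
Y^N_t(F)=N^{-d/2}\sum_{x\in\T_N^d}F(x/N)\big(n_x(N^2t)-\rho\big).
\]

\begin{theorem}\label{t.thm2}
For almost every $v$ and every $T>0$, we have $Y^N\Rightarrow Y$ in $C([0,T];\mathcal{D}'(\T^d))$ as $N\to\infty$, where $Y$ is the stationary process defined by
\begin{equation}\label{e.ou}
\partial_tY=D\Delta Y+\rho\sqrt{2D}\,\nabla\cdot\dot W.
\end{equation}
Here $\dot W$ is an $\R^d$-valued spacetime white noise, and $Y_0/\rho$ is an independent spatial white noise.
\end{theorem}

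Theorem~\ref{t.thm2} contains Fick's law in linear response. Start \eqref{e.nls} from independent Gaussians with variances $\rho+\varepsilon G(x/N)$. The derivative at $\varepsilon=0$ of the mean of $N^{-d}\sum_xF(x/N)n_x(N^2t)$ equals $\rho^{-2}\E[Y_t^N(F)Y_0^N(G)]$. The fourth moments of $Y^N_t(F)$ are bounded, so this converges to $\int_{\T^d}F\,e^{tD\Delta}G$.

\subsection{Context}
Deriving a diffusion equation for a conserved quantity of a nonlinear Hamiltonian lattice is an old problem, see \cite{BLR,Spohn}. A much studied intermediate problem allows a conservative noise. For anharmonic chains, Olla and Sasada \cite{OS} proved that the equilibrium energy fluctuations are diffusive when the noise itself exchanges energy between neighbors. If instead the noise acts on each site separately, all transport comes from the Hamiltonian, and the symmetric part of the generator has one conserved quantity per site. The spectral gap estimate on which the non-gradient method \cite{Var} rests is then unavailable.

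For noises of this second kind, the macroscopic equations that we know of in the literature on classical lattices concern linear dynamics. The harmonic chain with velocity flips is treated in \cite{Simon}, and with random masses in \cite{ES}. For anharmonic chains with flips, Bernardin and Olla \cite{BO} showed that the Green-Kubo conductivity is finite, without deriving a macroscopic equation. Liverani and Olla \cite{LO} derived a mesoscopic system of stochastic differential equations in a weak coupling limit.

For $\lambda=0$, equation \eqref{e.nls} is the Haken-Strobl model \cite{HS}. Its second moments solve a closed equation, and diffusion has been proved for several versions of it \cite{FS,KS,Let}, with a random potential in \cite{FS}. For $\lambda\neq0$ the equation for each moment involves higher ones, and those arguments do not apply. To our knowledge, Theorem~\ref{t.thm2} was not known for any $\lambda\neq0$.

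The scheme of our proof is the usual one \cite{CLO,LY,Var}: we write the current as the sum of a gradient, a term in the range of the generator, and a small error. Two observations make this possible without a spectral gap. First, within each Wiener chaos, the obstruction caused by the degenerate noise is a divergence on a lattice of dimension $dm$, and it is removed by a Helmholtz decomposition. Second, the cubic term points in the directions of the noise, so it couples the $m$-th chaos to the next with a strength of order $m$ only. This borderline growth is handled by the divergence of $\sum1/m$. That step adapts the graded sector condition of Sethuraman, Varadhan and Yau \cite{SVY} and its relaxation by Horv\'ath, T\'oth and Vet\H{o} \cite{HTV}, see also \cite{KLO}.

Our results concern fluctuations and linear response around $\mu_\rho$. We do not derive the nonlinear diffusion equation for density profiles of order one. The argument also does not cover higher powers in the nonlinearity, or the anharmonic chain with flips.

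\subsection*{Organization of the paper}
Section~\ref{s.pre} sets up the space of local observables and describes the action of the generator on it. Section~\ref{s.proof1} contains the decomposition of the current and the proof of Theorem~\ref{t.thm1}. Theorem~\ref{t.thm2} is proved in Section~\ref{s.proof2}.

\subsection*{Notations}
(i) Replacing $\psi$ by $\psi/\sqrt\rho$ and $\lambda$ by $\lambda\rho$, we assume $\rho=1$ from now on, and write $\mu=\mu_1$.

(ii) $\|\cdot\|_{L^p}$ refers to $\E$, so $v$ is fixed. We write $\bE$ for the expectation over both $v$ and $\psi\sim\mu$ on the whole lattice $\Z^d$.

(iii) $\tau_x$ translates functions of $(v,\psi)$, so that $\tau_xn_0=n_x$. We set $j_i=j_{0,e_i}$ and $\bar n=n_0-1$.

(iv) $a\les b$ means $a\leq Cb$, with $C$ independent of $N$ and of the parameter $\delta$ introduced below.

\section{Preliminaries}\label{s.pre}

Let $R_x=\ii(\psi_x\partial_{\psi_x}-\bar\psi_x\partial_{\bar\psi_x})$ be the derivative in the phase of $\psi_x$. The generator of \eqref{e.nls} is $L=A+\gamma S$, where $A=A_0+A_1$ and
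\[
A_0=\ii\sum_x\sum_{y\sim x}(\psi_y\partial_{\psi_x}-\bar\psi_y\partial_{\bar\psi_x}),\qquad
A_1=\sum_x(v_x+\lambda n_x)R_x,\qquad S=\sum_xR_x^2.
\]
The operators $R_x,A_0,A_1$ are antisymmetric in $L^2(\mu)$. For a real polynomial $f$ on the torus,
\begin{equation}\label{e.ito}
M^f_t=f(\psi(t))-f(\psi(0))-\int_0^tLf(\psi(s))\,\dd s
\end{equation}
is a continuous martingale with quadratic variation $2\gamma\int_0^t\sum_x(R_xf)^2\,\dd s$. We begin with the forward-backward martingale estimate of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{l.lz}
For $p\geq2$, $T>0$ and any real polynomial $f$,
\[
\Big\|\int_0^TSf(\psi(t))\,\dd t\Big\|_{L^p}\leq C(p,\gamma)\sqrt T\,\Big\|\Big(\sum_x(R_xf)^2\Big)^{1/2}\Big\|_{L^p}.
\]
\end{lemma}

\begin{proof}
The stochastic flow preserves $\mu$, and its inverse solves \eqref{e.nls} with all vector fields reversed. Hence $(\psi(T-t))_{t\leq T}$ is a stationary diffusion with generator $-A+\gamma S$. If $\hat M^f$ is its martingale \eqref{e.ito}, then $M_T^f+\hat M_T^f=-2\gamma\int_0^TSf\,\dd t$. The claim follows from the Burkholder-Davis-Gundy inequality and stationarity.
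\end{proof}

We now work on $\Z^d$. For finitely supported $a,b:\Z^d\to\Z_{\geq0}$, let $H_{a,b}=\wick{\prod_x\psi_x^{a_x}\bar\psi_x^{b_x}}$ be the Wick monomial, see \cite{Janson}. These functions are orthogonal in $L^2(\mu)$, with squared norms $a!\,b!$. They satisfy
\begin{align}
R_xH_{a,b}&=\ii(a_x-b_x)H_{a,b},\label{e.R}\\
n_xH_{a,b}&=H_{a+1_x,b+1_x}+(a_x+b_x+1)H_{a,b}+a_xb_xH_{a-1_x,b-1_x}.\label{e.n}
\end{align}
Since $A_0$ generates a linear flow preserving $\mu$, it commutes with Wick ordering.

For $m\geq1$, let $\cP_m$ be the space of real-valued finite sums $\sum c_{a,b}(v)H_{a,b}$ with $\sum_xa_x=\sum_xb_x=m$, where each $c_{a,b}$ is a polynomial in finitely many $v_x$. Let $\cP=\bigoplus_{m\geq1}\cP_m$. Define
\[
\lla f,g\rra=\sum_{x\in\Z^d}\bE[f\,\tau_xg],\qquad\|f\|^2=\lla f,f\rra .
\]
After taking the quotient by the null elements and completing, we obtain a Hilbert space $\cH$, which is the orthogonal sum of the closures $\cH_m$ of the spaces $\cP_m$.

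Let $P$ be the orthogonal projection that keeps the terms with $a=b$, that is, the average over all phases, and let $Q=1-P$. By \eqref{e.R} and \eqref{e.n}, and because $A_0$ changes $a-b$,
\begin{equation}\label{e.P}
SP=PS=0,\qquad A_1P=PA_1=0,\qquad PA_0P=0.
\end{equation}
The operators $A_0,A_1,S$ map $\cP$ into itself. For $\lla\cdot,\cdot\rra$, the first two are antisymmetric and the third is symmetric. On $Q\cP$ we have $-S\geq2$. We set
\[
\|f\|_1^2=\lla f,-Sf\rra\quad(f\in\cP),\qquad\|f\|_{-1}^2=\lla f,(-S)^{-1}f\rra\quad(f\in Q\cP).
\]

\begin{lemma}\label{l.structure}
The following statements hold.

(i) If $f\in\cP$ and $\|f\|=0$, then $f=\sum_{k=1}^d(\tau_{e_k}-1)h_k$ almost surely, for some $h_k\in\cP$.

(ii) $A_0$ and $S$ are bounded on $\cH_m$, and $A_1$ is bounded from $\cH_m$ to $\cH_{m-1}\oplus\cH_m\oplus\cH_{m+1}$, where $\cH_0=\{0\}$.

(iii) For $f\in\cH_{m+1}$ and $g\in\cH_m$,
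\begin{equation}\label{e.graded}
|\lla f,A_1g\rra|\leq|\lambda|(m+1)\,\|f\|\,\|g\|_1.
\end{equation}
\end{lemma}

\begin{proof}
Choose one pair $(a,b)$ in each translation class. Translating each term of $f$ changes $f$ by an expression of the form $\sum_k(\tau_{e_k}-1)h_k$. In this way we bring $f$ to the form $\sum c_{a,b}H_{a,b}$, with the sum running over the chosen pairs. The translates of a pair are all distinct, so
\begin{equation}\label{e.norm}
\|f\|^2=\sum a!\,b!\,\bE|c_{a,b}|^2.
\end{equation}
This gives (i), after taking real parts.

Each of the three operators sends a monomial of $\cP_m$ to a combination of at most $C_m$ monomials, with coefficients bounded by $C_m$. Each translation class is reached from at most $C_m$ classes. For $A_1$ this holds because only the sites with $a_x\neq b_x$ contribute, and these sites are the same for a monomial and for its images. So (ii) follows from \eqref{e.norm}.

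For (iii), we may assume that $f,g\in\cP$. Let $n_x^+$ and $n_x^-$ be the operators given by the first and the last term of \eqref{e.n}. They are adjoint to each other in $L^2(\mu)$. The part of $A_1$ that raises the degree is $\lambda\sum_xn_x^+R_x$. By translation invariance,
\[
\lla f,A_1g\rra=\lambda\,\bE\Big[\Big(\sum_yn_0^-\tau_yf\Big)\Big(\sum_zR_0\tau_zg\Big)\Big],
\]
where both sums are finite. In the same way,
\begin{equation}\label{e.dirichlet}
\bE\Big[\Big(\sum_zR_0\tau_zg\Big)^2\Big]=\|g\|_1^2,\qquad
\bE\Big[\Big(\sum_yn_0^-\tau_yf\Big)^2\Big]=\lla f,\textstyle\sum_xn_x^+n_x^-f\rra .
\end{equation}
The operator $\sum_xn_x^+n_x^-$ multiplies $H_{a,b}$ by $\sum_xa_xb_x$, which is at most $(m+1)^2$ on $\cP_{m+1}$. The Cauchy-Schwarz inequality gives \eqref{e.graded}.
\end{proof}

A local function can be viewed as a function on the torus once $N$ is large. The next lemma relates $\lla\cdot,\cdot\rra$ to the torus.

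\begin{lemma}\label{l.lln}
The following holds for almost every $v$. Let $G\in C(\T^d)$, and let $G_N$ be functions on $\T_N^d$ with $\max_x|G_N(x)-G(x/N)|\to0$. Then, for every local polynomial $\varphi$ in $(v,\psi,\bar\psi)$ and all $f,g\in\cP$,
\begin{gather*}
N^{-d}\sum_xG_N(x)\tau_x\varphi\to\bE[\varphi]\int_{\T^d} G\quad\text{in }L^2(\mu),\\
N^{-d}\int\Big(\sum_xG_N(x)\tau_xf\Big)\Big(\sum_xG_N(x)\tau_xg\Big)\dd\mu\to\lla f,g\rra\int_{\T^d} G^2.
\end{gather*}
\end{lemma}

\begin{proof}
The $\mu$-variance of the first average is $O(N^{-d})$. In the second expression only pairs of sites at bounded distance contribute, since $f$ and $g$ have zero $\mu$-mean for every $v$. Both claims therefore reduce to weighted averages of local polynomials in $v$. For each of the countably many monomials in $v$, Hoeffding's inequality and the Borel-Cantelli lemma give the convergence for a countable dense set of $G$. It then holds for all $G$ because $v$ is bounded.
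\end{proof}

From now on $v$ lies in this set of full measure.

\section{Proof of Theorem~\ref{t.thm1}}\label{s.proof1}

The main step is the following decomposition of the current.

\begin{proposition}\label{p.fd}
For every $\delta>0$ and $1\leq i\leq d$, there exist $g_i,h_{ik}\in\cP$ and $r_i\in Q\cP$ such that
\begin{equation}\label{e.fd}
j_i=-Lg_i-\sum_{k=1}^d(\tau_{e_k}-1)h_{ik}+r_i,\qquad\|r_i\|_{-1}\leq\delta.
\end{equation}
\end{proposition}

It is essential that $Pr_i$ vanishes exactly, because Lemma~\ref{l.lz} says nothing about functions in the kernel of $S$. The same method shows that the mass is the only conserved quantity in $\cH$, which is needed in Section~\ref{s.proof2}.

\begin{proposition}\label{p.conserved}
Every $h\in\cH$ with $\lla h,\bar n\rra=0$ belongs to the closure of $L\cP$ in $\cH$.
\end{proposition}

Both propositions rest on two lemmas. We write $w_m$ for the component of $w\in\cH$ in $\cH_m$, and set
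\[
Z_m=\{w\in Q\cH_m:PA_0w=0\}.
\]

\begin{lemma}\label{l.liouville}
If $w\in\cH$ satisfies $\lla w,Lw_m\rra=0$ for all $m\geq1$, then $Qw=0$.
\end{lemma}

\begin{lemma}\label{l.helmholtz}
For each $m\geq1$, the elements of $Q\cP_m$ that lie in $Z_m$ are dense in $Z_m$. Moreover, if $u\in P\cH_m$ and $A_0u=0$, then $u\in\R\bar n$ when $m=1$, and $u=0$ when $m\geq2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l.liouville}]
Let $E_\ell=\sum_{m\leq\ell}\|w_m\|_1^2$, which is finite by Lemma~\ref{l.structure}(ii). Sum the hypothesis over $m\leq\ell$. The terms $\lla w_{m'},Aw_m\rra$ with $m,m'\leq\ell$ cancel by antisymmetry. By \eqref{e.graded}, we are left with
\[
\gamma E_\ell=\lla w_{\ell+1},A_1w_\ell\rra\leq|\lambda|(\ell+1)\,\|w_{\ell+1}\|\,(E_\ell-E_{\ell-1})^{1/2}.
\]
Suppose that $E_{\ell_0}>0$ for some $\ell_0$. For $\ell>\ell_0$ we divide by $(\ell+1)E_\ell$ and use $E_\ell^2\geq E_\ell E_{\ell-1}$, to get
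\[
\frac{\gamma}{\ell+1}\leq|\lambda|\,\|w_{\ell+1}\|\Big(\frac1{E_{\ell-1}}-\frac1{E_\ell}\Big)^{1/2}.
\]
By the Cauchy-Schwarz inequality, the sum of the right-hand side over $\ell>\ell_0$ is at most $|\lambda|\,\|w\|\,E_{\ell_0}^{-1/2}$. The sum of the left-hand side is infinite. Hence $E_\ell=0$ for all $\ell$, which means that $Qw=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.helmholtz}]
We divide the proof into three steps.

\emph{Step 1. $A_0P$ is a gradient.} Let $K$ be the Hilbert space of families $c=(c(x))$ of real functions of $v$, indexed by $x=(x_1,\ldots,x_m)\in(\Z^d)^m$, such that
\[
c(x_1+z,\ldots,x_m+z)=\tau_zc(x),\qquad\|c\|_K^2=\sum_{x:\,x_1=0}\bE[c(x)^2]<\infty.
\]
By stationarity of $v$, the condition $x_1=0$ in the norm can be replaced by $x_l=z$, for any $l$ and $z$. Hence the permutations of the variables act unitarily on $K$, and so do the $dm$ commuting shifts $U_{l,i}$ that replace $x_l$ by $x_l+e_i$. Put $\nabla_{l,i}=U_{l,i}-1$.

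Call $c$ \emph{local} if only finitely many $c(x)$ with $x_1=0$ are nonzero, and these are polynomials in $v$. Local elements are dense in $K$, and they are stable under shifts and permutations. An element fixed by all the shifts does not depend on $x$, so it is a deterministic constant by ergodicity. If $m\geq2$, this constant is zero.

For symmetric $c\in K$, and for $b=(b_1,\ldots,b_d)\in K^d$ symmetric in $x_2,\ldots,x_m$, define
\begin{align*}
I(c)&=\sum_{x:\,x_1=0}c(x)\,\wick{n_{x_1}\cdots n_{x_m}},\\
J(b)&=\sum_{i=1}^d\sum_{x:\,x_1=0}b_i(x)\,\wick{j_{x_1,x_1+e_i}n_{x_2}\cdots n_{x_m}}.
\end{align*}
By \eqref{e.norm}, $I$ is an isomorphism from the symmetric elements of $K$ onto $P\cH_m$. The Wick products in $J$ that correspond to different bonds, or to different multisets $\{x_2,\ldots,x_m\}$, are orthogonal in $L^2(\mu)$. Therefore
\begin{equation}\label{e.kappa}
\lla J(b),J(b')\rra=\sum_i\langle\kappa_ib_i,b_i'\rangle_K.
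\end{equation}
Here the weights $\kappa_i(x)\in[1,C_m]$ are deterministic, translation invariant, and symmetric in $x_2,\ldots,x_m$. In particular, the range of $J$ is a closed subspace of $Q\cH_m$.

We have $A_0n_z=\sum_i(j_{z-e_i,z}-j_{z,z+e_i})$, and $A_0$ commutes with Wick ordering. Using the symmetry of $c$ and summing by parts, we obtain
\begin{equation}\label{e.grad}
A_0I(c)=m\,J(\nabla_{1,1}c,\ldots,\nabla_{1,d}c)\quad\text{in }\cH.
\end{equation}
If $A_0I(c)=0$, then \eqref{e.kappa}, \eqref{e.grad} and symmetry show that $c$ is fixed by all the shifts. This proves the second assertion of the lemma.

\emph{Step 2. Divergence-free fields.} Write $\alpha$ for a pair $(l,i)$. Call $\beta=(\beta_\alpha)\in K^{dm}$ divergence-free if $\sum_\alpha\nabla_\alpha^*\beta_\alpha=0$. We claim that local divergence-free fields are dense among all divergence-free fields.

Let $\beta$ be divergence-free and orthogonal to all the local divergence-free fields. For local $c$ and $\alpha\neq\alpha'$, the field with $\alpha$-component $\nabla_{\alpha'}^*c$, $\alpha'$-component $-\nabla_\alpha^*c$, and no other components, is local and divergence-free. Hence $\nabla_{\alpha'}\beta_\alpha=\nabla_\alpha\beta_{\alpha'}$, and
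\[
\sum_{\alpha'}\|\nabla_{\alpha'}\beta_\alpha\|_K^2=\Big\langle\beta_\alpha,\nabla_\alpha\sum_{\alpha'}\nabla_{\alpha'}^*\beta_{\alpha'}\Big\rangle_K=0.
\]
So each $\beta_\alpha$ is a constant, which vanishes if $m\geq2$. If $m=1$, then $\beta$ is itself local, hence orthogonal to itself. In both cases $\beta=0$, and the claim follows.

\emph{Step 3. Conclusion.} By antisymmetry, $Z_m$ is the orthogonal complement of $A_0P\cH_m$ in $Q\cH_m$. Let $W$ be the orthogonal complement of the range of $J$ in $Q\cH_m$. By \eqref{e.grad}, $W\subset Z_m$. Write an element of $Q\cP_m$ as a real combination of the real and imaginary parts of the monomials. The projection onto the range of $J$ keeps some of these terms and discards the others. It thus preserves $Q\cP_m$, and so polynomials are dense in $W$.

It remains to approximate an element $J(b)\in Z_m$. Define
\[
\beta_{l,i}(x)=(\kappa_ib_i)(x_l,x_1,\ldots,x_{l-1},x_{l+1},\ldots,x_m).
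\]
The map $b\mapsto\beta$ is an isomorphism onto the fields that are invariant under simultaneous permutations of the variables and of the index $l$. Moreover, $b$ is local if and only if $\beta$ is. For symmetric $c$, \eqref{e.kappa} and \eqref{e.grad} give
\[
\lla J(b),A_0I(c)\rra=m\sum_i\langle\kappa_ib_i,\nabla_{1,i}c\rangle_K=\Big\langle\sum_\alpha\nabla_\alpha^*\beta_\alpha,c\Big\rangle_K.
\]
Since $\sum_\alpha\nabla_\alpha^*\beta_\alpha$ is symmetric, $J(b)\in Z_m$ if and only if $\beta$ is divergence-free. We approximate $\beta$ using Step 2, and average the approximations over the permutations. The corresponding $b'$ are local, $J(b')\in Z_m$, and $J(b')\to J(b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.fd}]
Let $\mathcal G=\{g\in\cP:\|PA_0g\|=0\}$. By \eqref{e.P}, $Lg=QLg$ in $\cH$ for $g\in\mathcal G$. We claim that $QL\mathcal G$ is dense in $Q\cP$ for $\|\cdot\|_{-1}$.

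If not, there is a nonzero linear functional on $Q\cP$ that is bounded for $\|\cdot\|_{-1}$ and vanishes on $QL\mathcal G$. Since $\|\cdot\|_{-1}\leq\|\cdot\|$, it is represented by some nonzero $w\in Q\cH$. Thus
\begin{equation}\label{e.dual}
\lla w,Lg\rra=0\qquad\text{for all }g\in\mathcal G.
\end{equation}
By \eqref{e.P}, every $g\in P\cP_m$ lies in $\mathcal G$ and satisfies $Lg=A_0g$. So \eqref{e.dual} gives $w_m\in Z_m$. By Lemma~\ref{l.helmholtz}, $w_m$ is then a limit of elements of $\mathcal G\cap\cP_m$. As $L$ is bounded on $\cH_m$, \eqref{e.dual} gives $\lla w,Lw_m\rra=0$. Lemma~\ref{l.liouville} now yields $w=0$, a contradiction.

Since $j_i\in Q\cP$, we can choose $g_i\in\mathcal G$ such that $r_i=j_i+QLg_i$ satisfies $\|r_i\|_{-1}\leq\delta$. The difference $j_i+Lg_i-r_i=PA_0g_i$ has norm zero, so Lemma~\ref{l.structure}(i) provides the functions $h_{ik}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conserved}]
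It suffices to show that any $u\in\cH$ orthogonal to $L\cP$ is a multiple of $\bar n$. By density, $\lla u,Lu_m\rra=0$ for all $m$, so $Qu=0$ by Lemma~\ref{l.liouville}. By \eqref{e.P} we then have $\lla u,A_0g\rra=\lla u,Lg\rra=0$ for all $g\in\cP$. Hence $A_0u_m=0$ for all $m$, and Lemma~\ref{l.helmholtz} applies.
\end{proof}

We can now define the diffusivity. The next lemma is the Einstein relation between the noise and the drift produced by \eqref{e.fd}.

\begin{lemma}\label{l.einstein}
There is a constant $D$ such that, for any choice of the decompositions \eqref{e.fd} and any $\xi\in\R^d$, the three quantities
\[
\gamma\Big\|\sum_i\xi_ig_i\Big\|_1^2,\qquad\sum_{i,k}\xi_i\xi_k\lla g_i,j_k\rra,\qquad\sum_{i,k}\xi_i\xi_k\lla h_{ik},\bar n\rra
\]
converge to $D|\xi|^2$ as $\delta\to0$.
\end{lemma}

\begin{proof}
In $\cH$, equation \eqref{e.fd} reads $-Lg_i=j_i-r_i$. Let $g_i',r_i'$ be another decomposition, with error $\delta'$. Then
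\[
\gamma\|g_i-g_i'\|_1^2=\lla g_i-g_i',r_i'-r_i\rra\leq(\delta+\delta')\|g_i-g_i'\|_1.
\]
So the first quantity converges to a quadratic form in $\xi$ that does not depend on the choices made. Reflections and permutations of the coordinates map decompositions to decompositions. The form is therefore invariant under them, and equals $D|\xi|^2$ for some $D$. The second quantity differs from the first by $\sum_{i,k}\xi_i\xi_k\lla g_i,r_k\rra=O(\delta)$.

For the third, apply the functional $\pi_k(f)=\sum_xx_k\,\bE[f\,\tau_x\bar n]$ to \eqref{e.fd}. It vanishes on $Q\cP$, and $\pi_k((\tau_{e_l}-1)h)=\mathbf 1_{k=l}\lla h,\bar n\rra$. Since $Sn_x=A_1n_x=0$, a summation by parts gives
\[
\pi_k(Lg)=-\sum_xx_k\,\bE[g\,A_0n_x]=-\lla g,j_k\rra.
\]
Hence $\lla h_{ik},\bar n\rra=\lla g_i,j_k\rra$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.thm1}]
We take $i=1$ and drop this index. For $f\in\cP$, write $f^N=N^{-d/2}\sum_{x\in\T_N^d}\tau_xf$. The gradient terms in \eqref{e.fd} sum to zero on the torus, so \eqref{e.ito} gives
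\[
\int_0^Tj^N\dd t=M_T^{g^N}-g^N(\psi(T))+g^N(\psi(0))+\int_0^Tr^N\dd t.
\]
Let $N\to\infty$. By Lemma~\ref{l.lln}, $\|M_T^{g^N}\|_{L^2}^2\to2\gamma T\|g\|_1^2$ and $\|g^N\|_{L^2}\to\|g\|$. By Lemma~\ref{l.lz} applied to $(S^{-1}r)^N$, the $L^2$ norm of the last term has upper limit at most $C\delta\sqrt T$. We divide by $\sqrt{2T}$, let $T\to\infty$, and then let $\delta\to0$. By Lemma~\ref{l.einstein}, this proves the Green-Kubo formula.

We turn to \eqref{e.bounds}. Put
\[
q=2\,\mathrm{Re}(\bar\psi_0\psi_{e_1}),\qquad\omega=v_{e_1}-v_0+\lambda(n_{e_1}-n_0).
\]
Then $Sj=-2j$, $Sq=-2q$, $A_1j=\omega q$, $A_1q=-\omega j$, and $\|j\|^2=2$. Thus $\|j\|_{-1}=1$, and
\[
D=\lim_{\delta\to0}\lla g,j\rra\leq\lim_{\delta\to0}\|g\|_1=\sqrt{D/\gamma},
\]
which gives $D\leq1/\gamma$.

For the lower bound, note that
\[
A_0j=\sum_{|z|=1}(1-\tau_{-z})\,2\,\mathrm{Re}(\bar\psi_0\psi_{e_1+z})
\]
vanishes in $\cH$. Therefore
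\[
2=\lla j,-Lg+r\rra=\lla\omega q+2\gamma j,g\rra+\lla j,r\rra\leq\|\omega q+2\gamma j\|_{-1}\|g\|_1+\delta.
\]
The variables $n_x$ are exponential with mean one. So $\|\omega q\|^2=2\,\bE[\omega^2n_0n_{e_1}]=4\sigma_v^2+8\lambda^2$, and
\[
\|\omega q+2\gamma j\|_{-1}^2=2\sigma_v^2+4\lambda^2+4\gamma^2.
\]
Letting $\delta\to0$ gives the lower bound in \eqref{e.bounds}.

It remains to show that $D\leq C(d,\gamma)|\lambda|^{-1/2}$, and we may assume $|\lambda|\geq1$. Let
\[
\chi(s)=\frac{s}{s^2+|\lambda|},\qquad\theta=\frac{|\lambda|}{\omega^2+|\lambda|},\qquad\varphi=-\chi(\omega)\,q.
\]
The function $\varphi$ is not a polynomial. It is, however, local and smooth, with zero $\mu$-mean and derivatives of polynomial growth. So the pairings and integrations by parts used above apply to it.

Under $\psi\mapsto\bar\psi$, the function $\varphi$ is even, while $j$ and $A\varphi$ are odd. Hence $\lla j,\varphi\rra=0$, and $j-A\varphi$ has zero average over the phases. Using $Ag=r-j-\gamma Sg$ in $\cH$, we get
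\begin{align*}
\lla g,j\rra&=\lla Qg,j-A\varphi\rra-\lla r,\varphi\rra+\gamma\lla Sg,\varphi\rra\\
&\leq\|g\|_1\big(\|j-A\varphi\|+\gamma\|\varphi\|_1\big)+\delta\|\varphi\|_1.
\end{align*}
Letting $\delta\to0$, we obtain $\gamma D\leq(\|j-A\varphi\|+\gamma\|\varphi\|_1)^2$. Now
\[
j-A\varphi=\theta j+\chi(\omega)A_0q+\lambda\chi'(\omega)\,q\,A_0(n_{e_1}-n_0),
\]
with $|\chi|\leq|\lambda|^{-1/2}$ and $|\lambda\chi'(\omega)|\leq\theta$. Moreover $\int_0^\infty\theta^2\,\dd n_{e_1}\leq2|\lambda|^{-1/2}$. It follows that $\bE[\theta^2p^2]\leq C(p)|\lambda|^{-1/2}$ for every fixed real polynomial $p$ in $(\psi,\bar\psi)$. All the functions involved depend on a fixed number of sites, so
\[
\|j-A\varphi\|^2\leq C(d)|\lambda|^{-1/2},\qquad\|\varphi\|_1^2\leq C(d)|\lambda|^{-1}.
\]
This proves the last bound.
\end{proof}

\section{Proof of Theorem~\ref{t.thm2}}\label{s.proof2}

We first explain informally where the two terms of \eqref{e.ou} come from. For $f\in\cP$ and a function $G$ on $\T_N^d$, write
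\[
\cY_t(G;f)=N^{-d/2}\sum_xG(x)\,\tau_xf(\psi(N^2t)).
\]
Fix $F\in C^\infty(\T^d)$, and define its discrete derivatives
\[
F_i(x)=N\big(F(\tfrac{x+e_i}N)-F(\tfrac xN)\big),\qquad F_{ik}(x)=N\big(F_i(x)-F_i(x-e_k)\big).
\]
By \eqref{e.cont},
\begin{equation}\label{e.increment}
Y_t^N(F)-Y_0^N(F)=N\sum_i\int_0^t\cY_s(F_i;j_i)\,\dd s.
\end{equation}
When we insert \eqref{e.fd}, the term $Lg_i$ produces a martingale, which becomes the noise in \eqref{e.ou}. The gradient term absorbs the factor $N$ through a second summation by parts. After averaging in time, only the component of $h_{ik}$ along the conserved quantity $\bar n$ survives, and this gives the Laplacian. Lemma~\ref{l.einstein} shows that both coefficients equal $D$.

More precisely, \eqref{e.increment}, \eqref{e.fd} and \eqref{e.ito} give, for $N$ large,
\begin{equation}\label{e.decomposition}
\begin{aligned}
Y_t^N(F)-Y_0^N(F)={}&M_t^{N,\delta}+\sum_{i,k}\int_0^t\cY_s(F_{ik};h_{ik})\,\dd s+N\sum_i\int_0^t\cY_s(F_i;r_i)\,\dd s\\
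&-\frac1N\sum_i\big(\cY_t(F_i;g_i)-\cY_0(F_i;g_i)\big),
\end{aligned}
\end{equation}
where $M^{N,\delta}$ is a continuous martingale with
\[
\langle M^{N,\delta}\rangle_t=\frac{2\gamma}{N^d}\int_0^t\sum_z\Big(\sum_{x,i}F_i(x)R_z\tau_xg_i\Big)^2(\psi(N^2s))\,\dd s.
\]
The passage to the limit uses three lemmas.

\begin{lemma}\label{l.bg}
Let $h\in\cP$, and let $G_N,G$ be as in Lemma~\ref{l.lln}. Then, for every $t$,
\[
\int_0^t\cY_s\big(G_N;h-\lla h,\bar n\rra\bar n\big)\,\dd s\to0\quad\text{in }L^2\text{ as }N\to\infty.
\]
\end{lemma}

\begin{lemma}\label{l.qv}
For every $t$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\Big\|\langle M^{N,\delta}\rangle_t-2Dt\int_{\T^d}|\nabla F|^2\Big\|_{L^2}=0.
\]
\end{lemma}

\begin{lemma}\label{l.tight}
We have $\|Y_t^N(F)\|_{L^4}\les1$ and $\|Y_t^N(F)-Y_s^N(F)\|_{L^4}\les|t-s|^{1/2}$. The sequence $(Y^N)$ is tight in $C([0,T];\mathcal{D}'(\T^d))$.
\end{lemma}

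\begin{proof}[Proof of Lemma~\ref{l.bg}]
Let $\varepsilon>0$. Since $\|\bar n\|=1$, Proposition~\ref{p.conserved} gives $f,f'\in\cP$ with
\[
h-\lla h,\bar n\rra\bar n=Lf+f',\qquad\|f'\|\leq\varepsilon.
\]
By stationarity and Lemma~\ref{l.lln}, the $L^2$ norm of the contribution of $f'$ has upper limit at most $t\varepsilon(\int G^2)^{1/2}$. By \eqref{e.ito}, $N^2\int_0^t\cY_s(G_N;Lf)\,\dd s$ is the sum of two boundary terms of norm $O(1)$ and a martingale of norm $O(N)$. So the contribution of $Lf$ tends to zero. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.qv}]
Let $\zeta_i=\sum_xR_0\tau_xg_i$, which is a local polynomial. Only sites $x$ at bounded distance from $z$ contribute to the inner sum in the quadratic variation. Up to an error of order $1/N$ in $L^2$, with a constant depending on $\delta$, its integrand is therefore
\[
\frac{2\gamma}{N^d}\sum_z\Big(\sum_i\partial_iF(z/N)\,\tau_z\zeta_i\Big)^2.
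\]
By stationarity, Lemma~\ref{l.lln} and \eqref{e.dirichlet}, we obtain
\[
\langle M^{N,\delta}\rangle_t\to2\gamma t\int_{\T^d}\Big\|\sum_i\partial_iF(y)\,g_i\Big\|_1^2\dd y\quad\text{in }L^2.
\]
It remains to apply Lemma~\ref{l.einstein}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.tight}]
The first bound holds because $Y_t^N(F)$ is a normalized sum of independent centered variables. For the second, we write $j_i=-\frac12Sj_i$ in \eqref{e.increment}. We then apply Lemma~\ref{l.lz}, with $p=4$ and time $N^2|t-s|$, to
\[
f=N^{-1-d/2}\sum_{x,i}F_i(x)\tau_xj_i,
\]
for which $\|\sum_z(R_zf)^2\|_{L^2}\les N^{-2}$. By Kolmogorov's criterion, $Y^N(F)$ is tight in $C([0,T];\R)$ for every smooth $F$. By Mitoma's theorem \cite{Mit}, this implies tightness in $C([0,T];\mathcal{D}'(\T^d))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.thm2}]
Let
\[
\cM_t^N(F)=Y_t^N(F)-Y_0^N(F)-D\int_0^tY_s^N(\Delta F)\,\dd s.
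\]
We compare this process with \eqref{e.decomposition}. For fixed $\delta$, the last term of \eqref{e.decomposition} tends to zero in $L^2$. By Lemmas~\ref{l.lz} and \ref{l.lln},
\[
\limsup_{N\to\infty}\Big\|N\int_0^t\cY_s(F_i;r_i)\,\dd s\Big\|_{L^2}\les\sqrt t\,\|r_i\|_{-1}\leq\delta\sqrt t.
\]
By Lemma~\ref{l.bg}, the terms containing $h_{ik}$ can be replaced by
\[
\int_0^tY_s^N\Big(\sum_{i,k}\lla h_{ik},\bar n\rra\,\partial_i\partial_kF\Big)\dd s.
\]
Only the symmetric part of the matrix $\lla h_{ik},\bar n\rra$ enters here. So by Lemma~\ref{l.einstein}, the test function converges uniformly to $D\Delta F$ as $\delta\to0$. We conclude that, for every $t$,
\begin{equation}\label{e.approx}
\lim_{\delta\to0}\limsup_{N\to\infty}\big\|\cM_t^N(F)-M_t^{N,\delta}\big\|_{L^2}=0.
\end{equation}

Let $Y$ be a limit point of $(Y^N)$, and define $\cM_t(F)$ from $Y$ as $\cM^N_t(F)$ is defined from $Y^N$. The processes $M^{N,\delta}$ and $(M^{N,\delta})^2-\langle M^{N,\delta}\rangle$ are martingales for a filtration to which $Y^N$ is adapted. We test their increments over $[s,t]$ against bounded continuous functions of finitely many variables $Y_{s'}^N(G)$ with $s'\leq s$. We then use \eqref{e.approx}, Lemma~\ref{l.qv}, and the uniform integrability given by Lemma~\ref{l.tight}. It follows that
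\[
\cM_t(F)\qquad\text{and}\qquad\cM_t(F)^2-2Dt\int_{\T^d}|\nabla F|^2
\]
are continuous martingales for the filtration of $Y$.

Since $\cM(F)$ is linear in $F$, L\'evy's characterization shows that these martingales are jointly Brownian and independent of $Y_0$, with covariance $2Dt\int\nabla F\cdot\nabla G$. By the classical central limit theorem, $Y_0$ is a white noise. If $F$ is an eigenfunction of $\Delta$, the definition of $\cM(F)$ is a linear equation that determines $Y_t(F)$ from $Y_0(F)$ and $\cM(F)$. Hence $Y$ has the law of the solution of \eqref{e.ou}. The limit point is thus unique, and the whole sequence converges.
\end{proof}

\end{document}
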